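\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,parskip,thm-restate}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}\newcommand{\E}{\mathbb{E}}\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}\newcommand{\tO}{\widetilde{O}}
\newcommand{\KL}{\mathsf{KL}}\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Var}{\mathrm{Var}}\newcommand{\Cov}{\mathrm{Cov}}\newcommand{\Law}{\mathrm{Law}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ma}{\mathbf{A}}\newcommand{\mb}{\mathbf{B}}\newcommand{\mc}{\mathbf{C}}
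\newcommand{\md}{\mathbf{D}}\newcommand{\me}{\mathbf{E}}\newcommand{\mh}{\mathbf{H}}
\newcommand{\id}{\mathbf{I}}\newcommand{\mm}{\mathbf{M}}\newcommand{\mproj}{\mathbf{P}}
\newcommand{\mq}{\mathbf{Q}}\newcommand{\tmh}{\widetilde{\mathbf{H}}}
\newcommand{\va}{\mathbf{a}}\newcommand{\vb}{\mathbf{b}}\newcommand{\ve}{\mathbf{e}}
\newcommand{\vg}{\mathbf{g}}\newcommand{\vq}{\mathbf{q}}\newcommand{\vs}{\mathbf{s}}
\newcommand{\vu}{\mathbf{u}}\newcommand{\vv}{\mathbf{v}}\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}\newcommand{\vz}{\mathbf{z}}
\newcommand{\vtau}{\boldsymbol{\tau}}\newcommand{\vsig}{\boldsymbol{\sigma}}
\newcommand{\vrho}{\boldsymbol{\rho}}
\newcommand{\calX}{\mathcal{X}}\newcommand{\calK}{\mathcal{K}}\newcommand{\calR}{\mathcal{R}}
\newcommand{\calN}{\mathcal{N}}\newcommand{\calF}{\mathcal{F}}\newcommand{\calE}{\mathcal{E}}
\newcommand{\barm}{\bar{m}}

\title{Polytope Sampling at the Speed of Interior-Point Methods}
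\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniform distribution on a polytope with $m$ constraints in $n$ dimensions can be sampled to high accuracy in expected time $\tO(mn^{3/2})$, with no warm start or prior rounding. Our algorithm takes $\tO(\sqrt n)$ iterations of amortized cost $\tO(mn)$. On dense inputs, both figures match the Lee--Sidford interior-point method for linear programming. The recent sampler of Gu, Shi, Tian, and Yang \cite{GSTY26} takes $\tO(m)$ iterations of cost $O(mn^{\omega-1})$, so for $m=O(n)$ we reduce the runtime from $\tO(n^{\omega+1})$ to $\tO(n^{5/2})$. The algorithm cools a weighted logarithmic barrier, and samples each intermediate measure by running billiards in a lifted polytope.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\calX:=\{\vx\in\R^n:\ma\vx<\vb\}$ be a bounded, nonempty polytope with $\ma\in\R^{m\times n}$. Two basic computational problems on $\calX$ are to minimize a linear function, and to draw a point from the uniform distribution $\pi$. Barrier functions underlie the best algorithms for both. For optimization, the logarithmic barrier gives $\tO(\sqrt m)$ iterations \cite{Ren88}, and reweighting its terms gives $\tO(\sqrt n)$ iterations \cite{LS14}. Inverse maintenance brings the amortized cost of each iteration down to $\tO(mn)$ on dense inputs \cite{LS15}, which is the cost of reading $\ma$.

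Samplers have been much slower. The Dikin walk \cite{KN12} and its successors \cite{LV18,GKV24,KV24,Koo26,CK26} borrow the geometry of interior-point methods, but their iteration bounds are superlinear in $n$. Gu, Shi, Tian, and Yang \cite{GSTY26} recently obtained $\tO(m)$ iterations, which matches the Poincar\'e constant of $\pi$ in the log barrier metric. Each of their iterations factors a new Hessian, for a total time of $\tO(m^2n^{\omega-1})$, where $\omega$ is the matrix multiplication exponent. This leaves a gap in both the number of iterations and their cost, and raises the following question.

\begin{center}
\textit{Can a polytope be sampled in $\tO(\sqrt n)$ iterations of nearly-linear amortized cost?}
\end{center}

Algorithms for general convex bodies do not answer this question. They first put the body in near-isotropic position \cite{MV19,JLLV26}. Liu, Peng, Stepin, and Tang \cite{LPST26} do so with a near-optimal $\tO(n^3)$ membership queries, using reflected dynamics. Estimating a covariance matrix takes at least $n$ samples, so this route would cost $mn^2$ even at one pass over $\ma$ per sample.

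\subsection{Our results}

We answer the question affirmatively.

\begin{restatable}{theorem}{restatemain}\label{thm:main}
Let $\delta\in(0,\frac12)$, and suppose we are given $\vx_0$ and $0<r<R$ such that $\mathbb{B}_2(\vx_0,r)\subset\calX\subset\mathbb{B}_2(\vx_0,R)$. There is an algorithm whose output $\vx$ satisfies $\TV(\Law(\vx),\pi)\le\delta$, and whose expected runtime is
\[O\left(mn^{\frac32}\log\frac{2R}{r}\cdot\polylog\left(\frac m\delta\log\frac{2R}r\right)\right).\]
\end{restatable}

The input is the same as in Theorem 2 of \cite{GSTY26}. We improve that runtime by a factor of $mn^{\omega-5/2}$, up to logarithms, which is at least $\sqrt n$ for every $m$ and every possible value of $\omega$. For example, with the recently announced bound $\omega\le\frac94$ \cite{Ope26} and $m=O(n)$, the exponent drops from $3.25$ to $2.5$. Table~\ref{tab:main} gives further comparisons. Our proof only uses $\omega<\frac52$ \cite{CW82}, and it does not use any bound on the KLS constant.

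\begin{remark}
Unlike that of \cite{GSTY26}, our runtime holds in expectation. We also do not claim that it is optimal. Linear programs can now be solved in time $\tO(mn+n^{5/2})$ \cite{BLL21} or $m^{\omega+o(1)}$ \cite{CLS19,LP26}. We were not able to match these bounds in general, and whether sampling is possible in time $\tO(mn^{\omega-1})$ remains open.
\end{remark}

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lcc@{}}
\toprule
\textbf{Result}&\textbf{Iterations}&\textbf{Cost/iteration}\\
\midrule
Ball walk, \cite{JLLV26}&$n^{7/2}$&at least $m$\\
Reflected dynamics, \cite{LPST26}&$n^3$ queries&$mn$\\
\midrule
Dikin walk, \cite{KN12}&$mn^2$&$mn^{\omega-1}$\\
Riemannian HMC, \cite{LV18}&$mn^{2/3}$&$mn^{\omega-1}$\\
Riemannian HMC, \cite{GKV24}&$m^{1/3}n^{4/3}$&N/A\\
Weighted Dikin walk, \cite{Koo26}&$n^{41/16}$&$mn^{\omega-1}$\\
Weighted Dikin walk, \cite{CK26} (warm start)&$n^2$&$mn^{\omega-1}$\\
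Functional stochastic localization, \cite{GSTY26}&$m$&$mn^{\omega-1}$\\
\midrule
Lifted billiards, Theorem~\ref{thm:main}&$\sqrt n$&$mn$ amortized\\
\bottomrule
\end{tabular}
\caption{Polytope samplers, with logarithmic factors omitted. Earlier entries follow Table 1 of \cite{GSTY26}, except \cite{LPST26}, whose membership queries are charged at their direct cost.}\label{tab:main}
\end{table}

\subsection{Our techniques}

Write $\vs(\vx):=\vb-\ma\vx$ for the slacks. As in \cite{KV24,GSTY26}, we approach $\pi$ through barrier measures $\pi_\vw\propto\prod_i\vs_i^{\vw_i}$. For now, think of $\vw_i\approx\frac{tn}m$, where $t$ decreases from about $1$ to about $\frac1n$. Halving $t$ takes about $\sqrt{tn}$ steps if each measure is to be a warm start for the next. We implement one step in time $\tO(mn/\sqrt t)$, so that every halving costs $\tO(mn^{3/2})$.

\textbf{Billiards in a lifted polytope.} The measure $\pi_\vw$ is the marginal of the uniform measure on the convex body $\{0\le\vu_i\le\vs_i(\vx)^{\vw_i}\}$. We show that a rescaled, polyhedral version of this body satisfies Talagrand's inequality with a polylogarithmic constant. The metric is a \emph{fixed} Euclidean one, given by the barrier Hessian at the mean of $\pi_\vw$. Unlike a covariance matrix, this metric can be learned from $\tO(1)$ samples. We then show that billiards with Gaussian velocities, a variant of the walk of \cite{GP14}, contract relative entropy in time $\tO(1)$.

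\textbf{Lazy collision detection.} Following \cite{MV19}, we inspect a constraint only when the particle could have reached it. Constraint $i$ is inspected about $1+\sqrt{\vsig_im/(tn)}$ times, where $\vsig_i$ is its leverage score. Leverage scores sum to $n$, so there are $\tO(m/\sqrt t)$ inspections in all, and each costs $\tO(n)$. The speed of billiards enters here: the cost scales as $1/\sqrt t$, where a diffusive walk would pay $1/t$.

\textbf{Forgetting.} The next measure and metric are computed from the particle's own past, which could bias the particle. We therefore reveal only polynomially many bits about it. Entropy contraction erases this information in polylogarithmic time, which a spectral gap alone would not guarantee.

\textbf{Maintaining the metric.} Reflections need the product of $\ma$ with the inverse metric, which is too expensive to recompute at each step. To keep the metric from changing quickly, we make the weights track Vaidya's weights $t(\vsig_i+\frac nm)$ \cite{Vai89}. We use the mixed norm of \cite{LS14} and the potential of \cite{CLS19} for this, with the Brascamp--Lieb inequality in the role of Newton step stability. Low-rank updates in the style of \cite{LS15,CLS19} then cost $\tO(mn^{3/2})$ in total.

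\section{Preliminaries}\label{sec:prelims}

Section~\ref{ssec:notation} fixes our conventions, and Section~\ref{ssec:facts} collects the known results that we use.

\subsection{General notation}\label{ssec:notation}

We use the real RAM model. Arithmetic, $\exp$, $\log$, rounding, and scalar uniform and Gaussian draws take unit time. The letters $C,c$ denote large and small positive universal constants, which may change between occurrences. Scalar functions, products, and quotients act on vectors entrywise. The rows of $\ma$ are $\va^i$. We write $\|\vv\|_\mm^2:=\vv^\top\mm\vv$, and $\|\vv\|_\vw^2:=\sum_i\vw_i\vv_i^2$ for a positive vector $\vw$.

\textbf{Probability.} We write $\KL$ for relative entropy and $W_2$ for the quadratic Wasserstein distance. The notation $\nu\le C\mu$ compares densities. We use the Gibbs variational inequality
\begin{equation}\label{eq:gibbs}
\E_\nu[f]\le\KL(\nu\|\mu)+\log\E_\mu[e^f].
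\end{equation}
An algorithm \emph{simulates} a random variable $Z$ with \emph{error} $\zeta$ and \emph{cost} $B$ if the two can be coupled so that the algorithm outputs $Z$ on an event $\calE$ with $\Pr[\calE]\ge1-\zeta$, and $\E[\text{runtime}\cdot\ind_\calE]\le B$.

\subsection{Barrier measures, transport, and leverage scores}\label{ssec:facts}

For $\vw\in\R^m_{>0}$, let $\pi_\vw$ be the density on $\calX$ proportional to $\prod_i\vs_i(\vx)^{\vw_i}$. It is log-concave, so the following fact applies to each slack.

\begin{fact}[\cite{Lat99,LV07}]\label{fact:slack}
Let $S>0$ be a log-concave random variable with mean $h$. For all $\alpha>0$, $\Pr[S\le\alpha h]\le C\alpha$ and $\Pr[S\ge\alpha h]\le Ce^{-c\alpha}$. Hence $|\E\log S-\log h|\le C$ and $\E\exp(\frac12|\log S-\E\log S|)\le C$. Also, $\Var[\log S]\le C_1^2$ for a universal constant $C_1\ge1$.
\end{fact}

\begin{lemma}\label{lem:bl}
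Let $X\sim\pi_\vw$ and $U:=\sqrt\vw\log\vs(X)$. Then $\Var[F(U)]\le\E\|\nabla F(U)\|_2^2$ for locally Lipschitz $F$. If $F$ is $1$-Lipschitz, then $\E\exp|F(U)-\E F(U)|\le C$.
\end{lemma}
\begin{proof}
Let $\mb:=\diag(\sqrt\vw/\vs(\vx))\ma$. The Hessian of $-\log\pi_\vw$ is $\mb^\top\mb$, and the gradient of $F(U)$ in $\vx$ is $-\mb^\top\nabla F$. Since $\mb(\mb^\top\mb)^{-1}\mb^\top\preceq\id$, the first claim follows from the Brascamp--Lieb inequality \cite{BL76}. The second is the exponential concentration implied by a Poincar\'e inequality \cite{BL97}.
\end{proof}

\begin{fact}[Brenier and McCann; see Chapters 2, 4, and 5, \cite{Vil03}]\label{fact:ot}
Let $\nu,\mu$ be probability densities on a compact convex set $\calK\subset\R^D$. There is a convex $\varphi:\R^D\to\R$ such that $\nabla\varphi\in\calK$ almost everywhere, and $\nabla\varphi$ is a $W_2$-optimal map from $\nu$ to $\mu$. Its Alexandrov Hessian satisfies $\nu=\mu(\nabla\varphi)\det\nabla^2\varphi$, $\nu$-almost everywhere. If $X\sim\nu$ and $\nu_\theta:=\Law((1-\theta)X+\theta\nabla\varphi(X))$, then $\int\nu_\theta\log\nu_\theta$ is convex in $\theta\in[0,1]$.
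\end{fact}

For a vector $\vz\in\R^m$ of log-slacks, define the Hessian, leverage scores, and regularized scores
\[\mh(\vz):=\ma^\top\diag(e^{-2\vz})\ma,\qquad\vsig_i(\vz):=e^{-2\vz_i}\|\va^i\|^2_{\mh(\vz)^{-1}},\qquad\vtau_i(\vz):=\vsig_i(\vz)+\frac nm.\]
The vector $\vsig(\vz)$ is the diagonal of the orthogonal projection $\mproj(\vz)$ onto the range of $\diag(e^{-\vz})\ma$. In particular, $\vsig_i\in[0,1]$ and $\sum_i\vsig_i=n$.

\begin{lemma}[cf.\ \cite{Vai89,LS14}]\label{lem:jac}
The Jacobian of $\vz\mapsto\log\vtau(\vz)$ is $-2\mq$, where $\mq$ is self-adjoint for $\|\cdot\|_{\vtau(\vz)}$, has spectrum in $[0,1]$, and satisfies $\|\mq\|_{\infty\to\infty}\le2$.
\end{lemma}
\begin{proof}
Differentiating gives $\mq=\diag(\vtau)^{-1}(\diag(\vsig)-\mproj\circ\mproj)$. The entrywise square $\mproj\circ\mproj$ is positive semidefinite, has nonnegative entries, and has row sums $\vsig$. All three claims follow.
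\end{proof}

\part{Sampling a Barrier Measure}

\section{Oracle Implementation via Billiards}\label{sec:oracle}

This section implements one iteration of our sampler. Given a warm start for $\pi_\vw$, an iteration must estimate the mean log-slacks, and return a new sample that is independent of this estimate.

\begin{definition}[Observation]\label{def:obs}
Let $\eps,\zeta\in(0,\frac12)$, let $P:=\lceil C\eps^{-2}\log\frac m\zeta\rceil$, and let $X^1,\dots,X^{P+1}$ be i.i.d.\ from $\pi_\vw$. Round $\log\vs(X^k)$ entrywise to the nearest multiple of $\eps$, and let $\hat\vz$ be the average of these vectors over $k\le P$. We call $(\hat\vz,X^{P+1})$ an \emph{observation} of $\pi_\vw$.
\end{definition}

By Fact~\ref{fact:slack} and Bernstein's inequality, $\|\hat\vz-\E_{\pi_\vw}\log\vs\|_\infty\le\eps$ with probability at least $1-\zeta$.

\begin{proposition}\label{prop:oracle}
Let $\vw\in(0,1]^m$, and fix a constant $C_0$. Suppose we are given $\hat\vs$ with $\hat\vs_i/\E_{\pi_\vw}[\vs_i]\in[C_0^{-1},C_0]$ for all $i$. Let $\mm$ satisfy
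\[\mathbf{0}\prec\mm\preceq\ma^\top\diag(\vw/\hat\vs^2)\ma,\qquad\text{and set}\qquad\kappa_i:=1+\frac{\|\va^i\|_{\mm^{-1}}}{\hat\vs_i},\quad\kappa:=\sum_{i}\kappa_i.\]
Suppose that $\ma\mm^{-1}$ is available, and that $\calN(\mathbf{0},\mm^{-1})$ can be sampled in time $O(mn)$. Then, given a point whose law is at most $4\pi_\vw$, we can simulate an observation of $\pi_\vw$ with error $\zeta$ and cost $n\kappa\eps^{-2}\polylog(\frac\kappa{\eps\zeta})$.
\end{proposition}

Section~\ref{ssec:lift} constructs the lifted polytope, Section~\ref{ssec:entropy} proves that billiards mix in it, and Section~\ref{ssec:lazy} simulates them. Throughout, we set
\[L:=\left\lceil C\log\frac\kappa{\eps\zeta}\right\rceil,\qquad\eta:=2^{-L}.\]
Since $\kappa\ge m>n$, any fixed polynomial in $m,\kappa,\eps^{-1},L$ can be absorbed into a bound of the form $e^{-cL}$.

\subsection{The lifted polytope}\label{ssec:lift}

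Let $p_i(\vx):=\vs_i(\vx)/(L\hat\vs_i)$. Let $\phi_i:[0,1]\to[0,1]$ be the piecewise linear interpolant of $p\mapsto p^{\vw_i}$ at the multiples of $\eta$. It is concave and increasing, and
\begin{equation}\label{eq:phi}
\max\left\{p,\ p^{\vw_i}\left(1-\frac\eta p\right)\right\}\le\phi_i(p)\le p^{\vw_i}.
\end{equation}
Define the polygons $\calR_i:=\{(p,u):0\le p\le1,\ 0\le u\le\phi_i(p)\}$ and the polytope
\[\calK:=\left\{(\vx,\vu)\in\R^{n+m}:(p_i(\vx),\vu_i)\in\calR_i\text{ for all }i\right\}.\]
We never list the facets of $\calK$. We give $\R^{n+m}$ the Euclidean norm $(\|\vx\|_\mm^2+\|\vu\|_2^2)^{1/2}$. Let $\mu$ be uniform on $\calK$, with $\vx$-marginal $\mu^X$.

\begin{lemma}\label{lem:lift}
We have $\mu^X\propto a\pi_\vw$ for a function $a:\calX\to[0,1]$ with $\E_{\pi_\vw}[a]\ge1-e^{-cL}$. Moreover, every probability measure $\nu$ on $\calK$ satisfies
\[W_2^2(\nu,\mu)\le8L^2\left(\KL(\nu\|\mu)+e^{-cL}\right).\]
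\end{lemma}
\begin{proof}
Take $a:=\prod_i\ind_{p_i\le1}\phi_i(p_i)/p_i^{\vw_i}$. By \eqref{eq:phi} and Fact~\ref{fact:slack}, under $\pi_\vw$,
\[1-\E[a]\le\sum_i\left(\Pr[p_i>1]+\E\min\left\{1,\frac\eta{p_i}\right\}\right)\le e^{-cL}.\]
Let $\calK'\supseteq\calK$ be the body defined with $p^{\vw_i}$ in place of $\phi_i(p)$, and let $\mu'$ be uniform on $\calK'$. We claim that for all $\nu$ with finite relative entropy,
\begin{equation}\label{eq:t2}
W_2^2(\nu,\mu')\le4L^2\,\KL(\nu\|\mu').
\end{equation}
For $\nu$ supported on $\calK$, $\KL(\nu\|\mu')\le\KL(\nu\|\mu)-\log\E[a]$. So the lemma follows by applying \eqref{eq:t2} to both $\nu$ and $\mu$, and using the triangle inequality.

To prove \eqref{eq:t2}, use the coordinates $\xi_i:=\vu_i/p_i^{\vw_i}$. In them, $\mu'$ is the product of the uniform measure on $[0,1]^m$ with $\pi'$, the law $\pi_\vw$ conditioned on $\max_ip_i\le1$. The chain rule splits $\KL(\nu\|\mu')$ as $K_x+K_\xi$, where $K_x:=\KL(\nu^X\|\pi')$.

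We first couple the $\vx$-marginals, by the Bregman transport inequality of \cite{BL00}, whose proof we include. Let $X\sim\pi'$ and $X'\sim\nu^X$ be coupled as in Fact~\ref{fact:ot}. Set $X_\theta:=(1-\theta)X+\theta X'$ and $V:=-\log\pi'$. Convexity of the entropy gives
\[0\le\KL(\Law(X_\theta)\|\pi')\le\theta K_x-\E\left[(1-\theta)V(X)+\theta V(X')-V(X_\theta)\right].\]
The integrand is nonnegative. Dividing by $\theta$ and applying Fatou's lemma as $\theta\to0$ yields
\[\E[G]\le K_x,\qquad\text{where}\quad G:=\sum_i\vw_i(e^{h_i}-1-h_i),\quad h_i:=\log\frac{p_i'}{p_i},\]
and $p_i,p_i'$ are the values at $X,X'$. Since $p_i,p_i'\in(0,1]$, for every $w\in(0,1]$ we have
\[(p_i^w-(p_i')^w)^2\le\min\{1,w^2h_i^2\}\le w\min\{|h_i|,h_i^2\}\le e\cdot w(e^{h_i}-1-h_i).\]
Taking $w=\vw_i$ gives $\sum_i(p_i^{\vw_i}-(p_i')^{\vw_i})^2\le eG$. Taking $w=1$ and using the upper bound on $\mm$ gives $\|X-X'\|_\mm^2\le L^2\sum_i\vw_i(p_i-p_i')^2\le eL^2G$.

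Given $(X,X')$, now couple a uniform $\xi$ optimally with $\xi'\sim\nu(\cdot\mid X')$. The uniform measure on the cube is a $(2\pi)^{-1/2}$-Lipschitz bijective image of the standard Gaussian. Talagrand's Gaussian inequality $W_2^2\le2\KL$ \cite{Tal96} therefore gives $\E\|\xi-\xi'\|_2^2\le K_\xi$. Finally, $|\vu_i-\vu_i'|\le|\xi_i-\xi_i'|+|p_i^{\vw_i}-(p_i')^{\vw_i}|$, so our coupling costs at most $(eL^2+2e)K_x+2K_\xi$. This proves \eqref{eq:t2}.
\end{proof}

\subsection{Entropy contraction}\label{ssec:entropy}

Let $D:=n+m$, and let $\gamma$ be the standard Gaussian for our norm on $\R^D$. The billiard flow moves a point of $\calK$ at constant velocity, and reflects the velocity at each facet it hits. For $\mu\otimes\gamma$-almost every start, the flow is defined for all time, and has finitely many collisions in bounded time, each in the relative interior of a facet. It preserves $\mu\otimes\gamma$ (Chapter 6, \cite{CFS82}).

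A \emph{flight} draws a velocity from $\gamma$, runs the flow for an independent exponential time $T$ of mean $2L$, and returns the final position.

The next proof uses the Brenier map test function that Lu \cite{Lu26} introduced for kinetic Langevin dynamics. Entropy contraction for randomized Hamiltonian Monte Carlo with smooth potentials was proved in \cite{MW26,MSWW26}, and $L^2$ bounds with reflection in \cite{EL24}. Our addition is that collisions with a convex boundary can only increase the test function.

\begin{lemma}\label{lem:contract}
If a flight takes the law $\nu$ to the law $\nu'$, then $\KL(\nu'\|\mu)\le\frac89\KL(\nu\|\mu)+e^{-cL}$.
\end{lemma}
\begin{proof}
Work in orthonormal coordinates, and assume $K_0:=\KL(\nu\|\mu)<\infty$. Let $(Z,V)$ be the position and velocity at time $T$. Set $K_1:=\KL(\nu'\|\mu)$ and $K_2:=\E\,\KL(\Law(V\mid Z)\|\gamma)$. The flow preserves relative entropy to $\mu\otimes\gamma$, so the chain rule and convexity give
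\begin{equation}\label{eq:split}
K_1+K_2\le K_0.
\end{equation}
Let $\nabla\varphi$ transport $\nu'$ to $\mu$ as in Fact~\ref{fact:ot}. Since $\mu$ is uniform, $K_1=\E\log\det\nabla^2\varphi(Z)$. Let $\varphi_\alpha$ be a standard mollification of $\varphi$ at scale $\alpha$. It is smooth and convex, and $\nabla\varphi_\alpha\in\calK$ everywhere. Define
\[g(\vz,\vv):=\langle\vv,\nabla\varphi_\alpha(\vz)-\vz\rangle.\]
Between collisions, $g$ has derivative $\vv^\top(\nabla^2\varphi_\alpha(\vz)-\id)\vv$ along the flow. A collision at $\vz$ adds a positive multiple of the inward normal to $\vv$. This does not decrease $g$, because $\nabla\varphi_\alpha(\vz)\in\calK$. At time zero, $g$ has mean zero. Using the identity $\E\int_0^Tf(\theta)\,d\theta=2L\,\E f(T)$, we conclude that
\[2L\,\E\left[V^\top(\nabla^2\varphi_\alpha(Z)-\id)V\right]\le\E\langle V,\nabla\varphi_\alpha(Z)-Z\rangle.\]
As $\alpha\to0$, $\nabla\varphi_\alpha\to\nabla\varphi$ and $\nabla^2\varphi_\alpha\to\nabla^2\varphi$ almost everywhere, by Lebesgue differentiation. Also, $\E\|V\|_2^2=D$. So the inequality holds for $\varphi$ itself, by Fatou's lemma on the left and dominated convergence on the right.

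Now condition on $Z$, and apply \eqref{eq:gibbs} with reference measure $\gamma$ to the functions $\frac12\vv^\top(\id-\nabla^2\varphi(Z))\vv$ and $\frac1{4L}\langle\vv,\nabla\varphi(Z)-Z\rangle$. After averaging over $Z$, these give
\[\E\left[V^\top(\nabla^2\varphi(Z)-\id)V\right]\ge K_1-2K_2,\qquad\frac{\E\langle V,\nabla\varphi(Z)-Z\rangle}{2L}\le2K_2+\frac{W_2^2(\nu',\mu)}{16L^2}.\]
Combining with Lemma~\ref{lem:lift}, we get $K_1\le4K_2+\frac12(K_1+e^{-cL})$. Hence $K_1\le8K_2+e^{-cL}$, and the claim follows from \eqref{eq:split}.
\end{proof}

\subsection{Lazy collision detection}\label{ssec:lazy}

We now bound the cost of a flight from a warm start.

\begin{lemma}\label{lem:lazy}
A flight whose starting law is at most $5\mu$ can be simulated with error $e^{-cL}$ and cost $n\kappa\cdot\poly(L)$.
\end{lemma}
\begin{proof}
At the loss of a factor $5$, assume the starting law is $\mu$, so that the flow is stationary.

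\emph{Margins.} Let $\xi_i:=\vu_i/\phi_i(p_i)$, and define the margin
\[\Delta_i:=\tfrac12\,p_i(1-p_i)\,\xi_i(1-\xi_i).\]
The $\ell_\infty$ ball of radius $\Delta_i$ around an interior point $(p_i,\vu_i)$ lies in the interior of $\calR_i$. Indeed, $\Delta_i<\min\{p_i,1-p_i,\vu_i\}$, and concavity together with $\phi_i(p)\ge p$ gives
\[\phi_i(p_i-\Delta_i)-\vu_i\ge\phi_i(p_i)\left(1-\xi_i-\frac{\Delta_i}{p_i}\right)\ge\frac{p_i(1-\xi_i)}2>\Delta_i.\]
Both partial derivatives of $\xi_i$ in $(p_i,\vu_i)$ are at most $1/p_i$ in magnitude, so both partial derivatives of $\Delta_i$ are at most $1$ in magnitude.

Under $\mu$, $\xi_i$ is uniform and independent of $p_i$. Since $\mu^X\le2\pi_\vw$, Fact~\ref{fact:slack} applied to $p_i$ and to $1-p_i$ shows $\Pr[p_i(1-p_i)\le\alpha]\le CL\alpha$. Integrating over $\xi_i$ and then $p_i$, we obtain
\begin{equation}\label{eq:margin}
\E\min\{1,\alpha/\Delta_i\}\le CL^3\alpha\qquad\text{for all }\alpha\ge\eta.
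\end{equation}
The point with $\vx=\E_{\pi_\vw}[X]$ and all $\xi_i=\frac12$ has margins at least $c/L$. Since $p_i$ and $\vu_i$ are $\kappa_i$-Lipschitz, $\calK$ contains a ball of radius $r_\calK:=c/(L\kappa)$.

\emph{A good event.} Divide $[0,2L^2]$ into \emph{cells} of length $\eta$, and set $\beta_i:=L\kappa_i\eta$. We claim that the following hold with probability $1-e^{-cL}$.
\begin{enumerate}
\item $T\le2L^2$.
\item In each cell, and for each $i$, both $p_i$ and $\vu_i$ travel a total distance of at most $\beta_i$.
\item Each cell contains at most one collision.
\end{enumerate}
Item 1 fails with probability $e^{-L}$. For Item 2, at any fixed time $\dot p_i/\kappa_i$ is a centered Gaussian of variance at most $1$. By Jensen's inequality, the average $A$ of $|\dot p_i|/\kappa_i$ over a cell has $\E e^{LA}\le2e^{L^2/2}$, so $\Pr[A>L]\le2e^{-L^2/2}$. The same holds for $\vu_i$, and we take a union bound.

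For Item 3, let $\ell(\vz,\vv)$ be the time needed to cross the chord of $\calK$ through $\vz$ at velocity $\vv$. The number of complete chords of duration at most $\eta$ is at most $\int_0^{2L^2}\ind_{\ell\le\eta}/\ell$, integrated along the trajectory. Fix $\vv$, and let $\Omega$ be the projection of $\calK$ onto $\vv^\perp$. Then
\[\E_\mu\left[\frac{\ind_{\ell\le\eta}}\ell\right]=\frac{\|\vv\|\cdot\vol(\Omega\cap\{\ell\le\eta\})}{\vol(\calK)}.\]
The function $\ell$ is concave on $\Omega$, and is at least $2r_\calK/\|\vv\|$ at some point. Shrinking $\Omega$ toward that point shows $\vol(\Omega\cap\{\ell\le\eta\})\le(D\eta\|\vv\|/r_\calK)\vol(\Omega)$, and also $\vol(\calK)\ge r_\calK\vol(\Omega)/D$. Averaging over $\vv$, Item 3 fails with probability at most $2L^2D^3\eta/r_\calK^2\le e^{-cL}$.

\emph{The algorithm.} We store $\vx$ and each $\vu_i$ as linear functions of time, and keep inspection times in a priority queue. Every row is inspected at time zero. An inspection of row $i$ takes place at the start of a cell, and computes $k:=\lfloor\Delta_i/\beta_i\rfloor$. The next inspection of this row is scheduled $\max\{k,1\}$ cells later. If $k=0$, we also compute when $(p_i,\vu_i)$ would leave $\calR_i$ at its current velocity, by binary search over the edges. If the earliest such time over all rows lies in the current cell and precedes $T$, we perform that reflection.

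On the good event this is the true trajectory, since a row with $k\ge1$ cannot collide in the next $k$ cells. An inspection takes time $O(n+L)$. A reflection changes the velocity of $\vx$ by a multiple of $\mm^{-1}\va^i$ and the velocity of a single $\vu_i$, so it takes time $O(n)$.

It remains to count inspections. At the start of each of the $k':=\max\{k,1\}$ cells following an inspection, $\Delta_i\le(k+1)\beta_i+2k'\beta_i\le4k'\beta_i$. So row $i$ is inspected at most $1+\sum\min\{1,4\beta_i/\Delta_i\}$ times, where the sum is over the starts of all cells. By stationarity and \eqref{eq:margin}, this has expectation $O(L^6\kappa_i)$.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Proposition~\ref{prop:oracle}]
Lift the input point by drawing each $\vu_i$ uniformly from $[0,\phi_i(p_i)]$. Reweighting the input law by the function $a$ of Lemma~\ref{lem:lift} changes it by $e^{-cL}$ in total variation. We may therefore assume that the lifted point $Z_0$ has law at most $5\mu$. For $k\le P+1$, obtain $Z_k$ from $Z_{k-1}$ by $L$ flights, and let $O_k$ be the rounded log-slack vector of $Z_k$. We output $\frac1P\sum_{k\le P}O_k$ and the $\vx$-component of $Z_{P+1}$.

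Flights preserve $\mu$, so each starts from a law at most $5\mu$. Lemma~\ref{lem:lazy} then gives the stated cost, with total error $e^{-cL}$.

Each entry of $O_k/\eps$ is an integer whose mean absolute deviation is $O(1/\eps)$, by Fact~\ref{fact:slack}. So $O_k$ has Shannon entropy $O(m\log\frac1\eps)$. Writing $I$ for mutual information, we get
\[\E\,\KL(\Law(Z_k\mid O_1,\dots,O_k)\|\mu)=\KL(\Law(Z_k)\|\mu)+I(Z_k;O_1,\dots,O_k)=O\left(Pm\log\frac1\eps\right).\]
Applying Lemma~\ref{lem:contract} $L$ times to each conditional law gives $\E\,\KL(\Law(Z_{k+1}\mid O_1,\dots,O_k)\|\mu)\le e^{-cL}$ for $0\le k\le P$. By the chain rule and Pinsker's inequality, $(O_1,\dots,O_P,Z_{P+1})$ is within total variation $e^{-cL}$ of the law it would have if the $Z_k$ were i.i.d.\ from $\mu$. Finally, $\TV(\mu^X,\pi_\vw)\le e^{-cL}$ by Lemma~\ref{lem:lift}.
\end{proof}

\part{Polytope Sampling in $\tO(mn^{3/2})$ Time}

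\section{Weighted Cooling}\label{sec:cooling}

This section builds a sequence of barrier measures that starts at an explicit distribution and ends near $\pi$. For now we assume access to exact observations. Section~\ref{ssec:setup} states the procedure, Section~\ref{ssec:track} analyzes the weights, and Section~\ref{ssec:warm} proves warmness and correctness.

\subsection{Setup}\label{ssec:setup}

Translate so that $\vx_0=\mathbf{0}$, and set
\[d:=n+1,\quad\barm:=m+d,\quad\zeta:=\left(\frac\delta{m\log\frac{2R}r}\right)^C,\quad\Lambda:=\log\frac1\zeta,\quad\eps:=\frac c\Lambda,\quad N:=\lceil Cd\Lambda\rceil.\]
We add a variable $y$ and $d$ \emph{cone rows}, whose slacks are $y+\vx_1,\dots,y+\vx_n$ and $y-\sum_k\vx_k$. These slacks sum to $dy$. From now on, $\ma,\vs,\mh,\vsig,\vtau$ refer to this extended system, which has $\barm\le2m$ rows and $d$ columns. In particular, $\vtau_i=\vsig_i+d/\barm$. For $Y>0$, define on $\{\vs>\mathbf{0},\ y<Y\}$ the density
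\[\pi_{\vw,Y}(\vx,y)\propto(Y-y)^N\prod_{i\le\barm}\vs_i(\vx,y)^{\vw_i}.\]
We call $y<Y$ the \emph{lid}. It plays the role of the repeated objective constraint in \cite{Ren88}. We count it as $N$ rows of weight $1$ in Section~\ref{sec:oracle}, and as one row of weight $N$ in Lemma~\ref{lem:bl}. We discard the lid entries of each observed $\hat\vz$.

\begin{lemma}\label{lem:lid}
If $\|\vw\|_1\le2d$, then under $\pi_{\vw,Y}$ we have $\E[y]\le\frac Y2$, $\E[(Y-y)^{-2}]\le2Y^{-2}$, and $\Pr[y>\frac Y2]\le\zeta$.
\end{lemma}
\begin{proof}
Let $g(y):=\int\prod_i\vs_i^{\vw_i}\,d\vx$, integrated over the slice at height $y$. All slacks are nonnegative at the origin, so $g(\alpha y)\ge\alpha^{n+\|\vw\|_1}g(y)$ for $\alpha\in(0,1]$. Thus $g(y)/y^{3d-1}$ is nonincreasing, and $y/Y$ is stochastically dominated by $B\sim\mathrm{Beta}(3d,N+1)$. We have $\E[B]\le\frac12$ and $\E[(1-B)^{-2}]=(1+\frac{3d}N)(1+\frac{3d}{N-1})\le2$. Since $B$ is the $3d$-th smallest of $3d+N$ uniform variables, Hoeffding's inequality gives $\Pr[B>\frac12]\le e^{-cN}\le\zeta$.
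\end{proof}

\textbf{The schedule.} We use a deterministic sequence $(t_j,Y_j)_{j=0}^J$, starting at $t_0:=\frac1{2(1+d/\barm)}$ and $Y_0:=\zeta^2r/d^3$. Let $c_0$ be a small universal constant. In Phase 1, we keep $t$ fixed and raise $\log Y$ by $c_0\eps/\sqrt N$ per step, until $Y\ge NdR/\zeta$. In Phase 2, we keep $Y$ fixed and lower $\log t$ by $c_0\eps/(1+\sqrt{t_jd})$ per step, until $t\le\eps/d$. Halving $t$ takes $O((1+\sqrt{td})/\eps)$ steps, so
\begin{equation}\label{eq:S}
\max\{J,\sqrt n\}\le S:=\sum_{j=0}^Jt_j^{-1/2}\le\sqrt n\log\frac{2R}r\cdot\poly(\Lambda).
\end{equation}

\textbf{The weights.} The weights $\vw^j$ are chosen adaptively by Algorithm~\ref{alg:cool}. We write $\pi_j:=\pi_{\vw^j,Y_j}$ and $\vz^j:=\E_{\pi_j}\log\vs$. With $C_1$ as in Fact~\ref{fact:slack}, define
\[\|\vq\|_{(j)}:=\max\{\|\vq\|_\infty,\ 12C_1\|\vq\|_{\vw^j}\},\qquad\lambda:=200\log(30C_1\barm^2).\]

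\begin{algorithm}[ht]
\caption{$\mathsf{WeightedCooling}$}\label{alg:cool}
\DontPrintSemicolon
$\vw^0_i\gets\frac12$ on the cone rows, and $\vw^0_i\gets t_0d/\barm$ on the original rows\;
\For{$j=0,\dots,J$}{
$(\hat\vz^j,X_j)\gets$ a fresh observation of $\pi_j$ (Definition~\ref{def:obs})\;
$\hat\vtau^j\gets$ an estimate of $\vtau(\hat\vz^j)$ (Lemma~\ref{lem:lev})\;
\If{$j<J$}{
$\hat\vg\gets\sinh\big(\lambda\log(\vw^j/(t_j\hat\vtau^j))\big)$\;
$\vq\gets\arg\min\{\langle\hat\vg,\vq\rangle:\|\vq\|_{(j)}\le\eps\}$, and $\vw^{j+1}\gets\vw^je^{\vq}$\;
}}
$\ell\gets\langle\vw^J,\log\vs(X_J)-\hat\vz^J\rangle$\;
\textbf{Return:} the $\vx$-component of $X_J$ with probability $\min\{1,e^{-\ell-1}\}$, and otherwise reject\;
\end{algorithm}

The step $\vq$ is a multiple of $-\hat\vg/\vw^j$ clipped to $[-\eps,\eps]$, and is found by sorting in time $O(m\log m)$. We call step $j$ \emph{accurate} if
\begin{equation}\label{eq:acc}
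\|\hat\vz^j-\vz^j\|_\infty\le\eps\qquad\text{and}\qquad\|\log\hat\vtau^j-\log\vtau(\vz^j)\|_\infty\le6\eps.
\end{equation}

\begin{lemma}\label{lem:init}
An observation of $\pi_0$ can be simulated with error $O(\zeta)$ and cost $mn\cdot\poly(\Lambda)$. Moreover, $\|\log(\vw^0/(t_0\vtau(\vz^0)))\|_\infty\le\zeta$.
\end{lemma}
\begin{proof}
On the support of $\pi_0$, the cone rows force $\|\vx\|_\infty\le nY_0$. Each original row has $\vb_i\ge r\|\va^i\|_2$, so its slack is within a factor $1\pm\zeta^2/d$ of $\vb_i$. Dropping these rows therefore changes $\pi_0$ by $O(\zeta^2)$ in total variation. Without them, the cone slacks divided by $dY_0$, together with $1-y/Y_0$, have the law $\mathrm{Dirichlet}(\frac32,\dots,\frac32,N+1)$. We sample this law directly $P+1$ times.

The cone rows satisfy $\sum\va^i(\va^i)^\top\succeq\id$, so $\mh(\vz^0)\succeq(dY_0)^{-2}\id$. Each original row thus has $\vsig_i\le(2dY_0/r)^2\le\zeta^4$. The scores sum to $d$, so each cone row has $\vsig_i\in[1-m\zeta^4,1]$. The second claim follows.
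\end{proof}

\subsection{Tracking the leverage scores}\label{ssec:track}

Interpolate $\log\vw$, $\log t$, and $\log Y$ linearly between steps. This gives measures $\pi_\theta$ for real $\theta\in[0,J]$. Dots denote derivatives in $\theta$. Define
\[\vz(\theta):=\E_{\pi_\theta}\log\vs,\qquad\vrho(\theta):=\log\frac{\vw(\theta)}{t(\theta)\,\vtau(\vz(\theta))}.\]
Changing the weights moves $\vz$, and hence moves the target $t\vtau(\vz)$ that the weights are chasing. The next lemma shows that this feedback is stable.

\begin{lemma}\label{lem:track}
Suppose steps $0,\dots,j^\star$ are accurate. Then for all $j\le\min\{j^\star,J-1\}$ and $\theta\in[j,j+1]$,
\[\|\vrho\|_\infty\le0.01,\qquad\|\dot\vz\|_\infty\le C\eps,\qquad\|\dot\vz\|_{\vtau(\vz)}\le C\eps\,t_j^{-1/2}.\]
In particular, $\frac{td}{2\barm}\le\vw_i\le1$ for all $i$, and $\|\vw\|_1\le3td\le2d$.
\end{lemma}
\begin{proof}
The last sentence follows from the bound on $\vrho$ and $t\le t_0$. We show that $\Psi:=\sum_i\cosh(\lambda\vrho_i)$ never exceeds $15C_1\barm^2$, which implies $\|\vrho\|_\infty\le0.005$. This holds at $\theta=0$ by Lemma~\ref{lem:init}. By continuity, we may assume that $\|\vrho\|_\infty\le0.01$ up to the current $\theta\in[j,j+1]$. The norms defined by $\vw^j$, $\vw$, and $t\vtau$ then agree pairwise up to a factor $e^{0.01}$.

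\emph{Motion of $\vz$.} Differentiating under the integral gives $\dot\vz=\mc\vq+\ve$, where
\[\mc:=\Cov(\log\vs)\,\diag(\vw),\qquad\ve:=\Cov\left(\log\vs,\ \frac{N\dot Y}{Y-y}\right).\]
Lemma~\ref{lem:bl} gives $\Cov(\sqrt\vw\log\vs)\preceq\id$, so $\mc$ is self-adjoint for $\|\cdot\|_\vw$ with spectrum in $[0,1]$. Lemmas~\ref{lem:bl} and~\ref{lem:lid} also give $\Var[N\dot Y/(Y-y)]\le N\dot Y^2\E[(Y-y)^{-2}]\le2c_0^2\eps^2$. By Cauchy--Schwarz and Fact~\ref{fact:slack},
\begin{equation}\label{eq:motion}
\|\mc\vq\|_\infty\le C_1\|\vq\|_\vw,\qquad\|\ve\|_\vw\le2c_0\eps,\qquad\|\ve\|_\infty\le2C_1c_0\eps.
\end{equation}
This proves both bounds on $\dot\vz$.

\emph{Motion of $\vrho$.} With $\mq$ as in Lemma~\ref{lem:jac}, and $\me:=\frac12\id-\mq\mc$,
\[\dot\vrho=\vq-\frac{\dot t}t\mathbf{1}+2\mq\dot\vz=2\vq-2\me\vq+\left(2\mq\ve-\frac{\dot t}t\mathbf{1}\right).\]
We have $\|\mathbf{1}\|_{(j)}=O(1+\sqrt{t_jd})$. So by \eqref{eq:motion}, the term in parentheses has $\|\cdot\|_{(j)}$-norm at most $\eps/4$ if $c_0$ is small enough.

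We claim that $\|\me\vq\|_{(j)}\le\frac34\eps$. First, $\|\me\vq\|_\infty\le\frac\eps2+2C_1\|\vq\|_\vw\le\frac34\eps$. Second, write
\[\me\vq=(\id-\mq)\frac\vq2+\mq\left(\frac12\id-\mc\right)\vq.\]
In the $t\vtau$ inner product, $(\id-\mq)^2+\mq^2\preceq\id$. Therefore
\[\|\me\vq\|_{t\vtau}^2\le\left\|\frac\vq2\right\|_{t\vtau}^2+\left\|\left(\frac12\id-\mc\right)\vq\right\|_{t\vtau}^2\le\frac{e^{0.02}}2\|\vq\|_\vw^2.\]
This gives $\|\me\vq\|_{\vw^j}\le\frac{e^{0.03}}{\sqrt2}\|\vq\|_{\vw^j}\le\frac34\|\vq\|_{\vw^j}$, proving the claim. Altogether, $\|\dot\vrho-2\vq\|_{(j)}\le\frac74\eps$. Writing $\|\cdot\|_*$ for the dual norm of $\|\cdot\|_{(j)}$, the choice of $\vq$ now yields
\[\langle\hat\vg,\dot\vrho\rangle\le-\frac\eps4\|\hat\vg\|_*,\qquad\|\dot\vrho\|_{(j)}\le4\eps.\]

\emph{The potential.} Let $\vg:=\sinh(\lambda\vrho)$. By \eqref{eq:acc} and the last display, the arguments of $\vg_i$ and $\hat\vg_i$ differ by at most $10\lambda\eps\le\frac1{64}$. So $|\vg_i-\hat\vg_i|\le\frac1{32}(|\hat\vg_i|+1)$, and
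\[\frac{\dot\Psi}\lambda=\langle\vg,\dot\vrho\rangle\le-\frac\eps4\|\hat\vg\|_*+\frac\eps8(\|\hat\vg\|_*+\barm)=-\frac\eps8(\|\hat\vg\|_*-\barm).\]
Since $\vw^j_i\le1$, we have $\|\hat\vg\|_*\ge\|\hat\vg\|_\infty/(12C_1)$. If $\|\hat\vg\|_\infty\ge12C_1\barm$, then $\Psi$ does not increase during this step. Otherwise, $\Psi\le\sum_i(|\vg_i|+1)\le15C_1\barm^2$ throughout the step.
\end{proof}

\subsection{Warmness and correctness}\label{ssec:warm}

\begin{lemma}\label{lem:warm}
If $j<J$ and steps $0,\dots,j$ are accurate, then $\pi_j$ is within total variation $\zeta$ of a law that is at most $4\pi_{j+1}$.
\end{lemma}
\begin{proof}
Write $Y:=Y_j$ and $Y':=Y_{j+1}$, and take all expectations under $\pi_{j+1}$. Then $\pi_j/\pi_{j+1}=e^f/\E[e^f]$, where
\[f:=\langle\vw^j-\vw^{j+1},\log\vs\rangle+N\log\frac{(Y-y)_+}{Y'-y}+\text{const}.\]
Let $\tilde f\ge f$ be obtained by replacing $y$ with $\min\{y,Y'/2\}$ in the second term. Choose the constant so that $\E[\tilde f]=0$.

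We claim that $\tilde f$ is a $C\eps$-Lipschitz function of the vector $U$ in Lemma~\ref{lem:bl}. The first term has gradient norm $\|e^{-\vq}-\mathbf{1}\|_{\vw^{j+1}}\le C\eps$. For $y\le Y'/2$, the derivative of the second term in $\sqrt N\log(Y'-y)$ is $\sqrt N(Y'-Y)/(Y-y)\le C\eps$. Hence $\E\exp(|\tilde f|/(C\eps))\le C$.

By this bound and Lemma~\ref{lem:lid}, $f=\tilde f\ge-0.1$ with probability at least $0.9$, so $\E[e^f]\ge\frac34$. Thus $\pi_j\le2\pi_{j+1}$ on the set $\{\tilde f\le0.1\}$. The complement has $\pi_j$-mass at most $\frac43\E[e^{\tilde f}\ind_{\tilde f>0.1}]\le Ce^{-c/\eps}\le\zeta$. Conditioning $\pi_j$ on $\{\tilde f\le0.1\}$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:final}
Condition on all estimates, and suppose every step is accurate. Then Algorithm~\ref{alg:cool} accepts with probability at least $\frac1{10}$, and its accepted output is within total variation $O(\zeta)$ of $\pi$.
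\end{lemma}
\begin{proof}
Given the estimates, $X_J\sim\pi_J$. Lemma~\ref{lem:track} gives $W:=\|\vw^J\|_1\le3\eps$. By Jensen's inequality and Fact~\ref{fact:slack}, $\E\exp(|\ell|/(2W))\le C$, so $\E[e^{|\ell|}\ind_{|\ell|>1}]\le\zeta$. The acceptance probability is therefore at least $e^{-2}(1-\zeta)\ge\frac1{10}$.

The accepted point has density proportional to $\pi_J\min\{e,e^{-\ell}\}$. This is within $O(\zeta)$ of the density proportional to $\pi_Je^{-\ell}$, that is, to $(Y_J-y)^N$ on the extended polytope. The $\vx$-marginal of the latter is proportional to $(Y_J-h(\vx))^{N+1}$ on $\calX$, where
\[h(\vx):=\max\Big\{-\vx_1,\dots,-\vx_n,\sum_k\vx_k\Big\}\in[0,\sqrt nR].\]
Since $Y_J\ge NdR/\zeta$, this marginal is within $O(\zeta)$ of $\pi$.
\end{proof}

\section{Metric Maintenance}\label{sec:maint}

We now supply the linear algebra that Algorithm~\ref{alg:cool} and Proposition~\ref{prop:oracle} require. Section~\ref{ssec:lev} estimates leverage scores, Section~\ref{ssec:inv} maintains an approximate inverse Hessian, and Section~\ref{ssec:proof} proves Theorem~\ref{thm:main}. We use that $k\times k$ matrices can be multiplied and inverted in time $O(k^{5/2})$ \cite{CW82}.

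\subsection{Estimating leverage scores}\label{ssec:lev}

We use the sketch of \cite{SS11}. A random rounding step prevents the result from depending on the preconditioner.

\begin{lemma}\label{lem:lev}
For each $\hat\vz$ there is a random vector $\hat\vtau$, whose law depends only on $\hat\vz$, such that $\|\log\hat\vtau-\log\vtau(\hat\vz)\|_\infty\le2\eps$ with probability at least $1-\zeta$. Given $\tmh^{-1}$ with $\frac13\mh(\hat\vz)\preceq\tmh\preceq3\mh(\hat\vz)$, we can simulate $\hat\vtau$ with error $O(\zeta)$ and cost $mn\cdot\poly(\Lambda)$.
\end{lemma}
\begin{proof}
Let $\mathbf{G}\in\R^{\barm\times k}$ have i.i.d.\ $\calN(0,\frac1k)$ entries, where $k:=\lceil C\Lambda\eps^{-2}\rceil$. Let $\vtau_i'$ be $d/\barm$ plus the squared norm of row $i$ of $\mproj(\hat\vz)\mathbf{G}$. Obtain $\log\hat\vtau$ by rounding $\log\vtau'$ to a uniformly shifted grid of width $\eps$. The Johnson--Lindenstrauss lemma gives the stated accuracy.

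With probability $1-\zeta$, $O(\Lambda)$ steps of preconditioned Richardson iteration per column compute $\log\vtau'$ to within $\zeta\eps/\barm$. Over the random shift, an error of this size changes some rounded value with probability $O(\zeta)$.
\end{proof}

By Lemma~\ref{lem:jac}, $\log\vtau$ is $4$-Lipschitz in $\ell_\infty$. So, given the past, each step of Algorithm~\ref{alg:cool} is accurate with probability at least $1-2\zeta$.

\subsection{Inverse maintenance}\label{ssec:inv}

We resample rows when they change, as in \cite{LS15}, and batch the changes on the dyadic schedule of \cite{LV21}. Lemma~\ref{lem:track} provides the stability that this requires.

\begin{lemma}\label{lem:maint}
Fix a run of Algorithm~\ref{alg:cool} whose steps $0,\dots,j^\star$ are accurate. There is a data structure, using independent random coins, that reads $(\hat\vz^j,\hat\vtau^j)_{j\le j^\star}$ online. It maintains a nonnegative diagonal matrix $\md_j$, and the matrices $\tmh_j^{-1}$ and $\ma\tmh_j^{-1}$, where $\tmh_j:=\ma^\top\md_j\ma$. On an event of probability $1-O(J\zeta)$,
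\[\tfrac12\mh(\hat\vz^j)\preceq\tmh_j\preceq2\mh(\hat\vz^j)\qquad\text{for all }j\le j^\star.\]
Its expected runtime on this event is $mnS\cdot\poly(\Lambda)$.
\end{lemma}
\begin{proof}
To \emph{refresh} row $i$ at step $j$, let $\alpha_i:=\min\{1,C\Lambda\hat\vtau^j_i\}$. Set the $i$-th diagonal entry to $e^{-2\hat\vz^j_i}/\alpha_i$ with probability $\alpha_i$, and to zero otherwise. We refresh every row at step $0$. For $j\ge1$ and each power of two $b$ dividing $j$, let
\[\mathcal{I}_{j,b}:=\left\{i:\max\left\{|\hat\vz^j_i-\hat\vz^{j-b}_i|,\ |\log\hat\vtau_i^j-\log\hat\vtau_i^{j-b}|\right\}\ge13\eps\right\}.\]
At step $j$ we refresh the rows in $\bigcup_b\mathcal{I}_{j,b}$.

\emph{Approximation.} The time since a row was last refreshed splits into $O(\log J)$ dyadic intervals, and none of them triggered a refresh. So its stored values of $\hat\vz_i$ and $\log\hat\vtau_i$ are within $O(\eps\log J)\le0.1$ of the current ones. The rows are sampled independently, with probabilities at least $\min\{1,C\Lambda\vsig_i\}$. The matrix Chernoff bound \cite{Tro12} gives the approximation at each step with probability $1-\zeta$.

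\emph{Runtime.} Write $\vtau(\theta):=\vtau(\vz(\theta))$, and fix $i\in\mathcal{I}_{j,b}$. By \eqref{eq:acc}, the speed $v_i:=|\dot\vz_i|+|\dot\vtau_i/\vtau_i|$ has integral at least $\eps$ over $[j-b,j]$. Move backward from $j$ until this integral reaches $\eps$. On that stretch $\vtau_i\ge e^{-\eps}\vtau_i(j)$, so
\[\int_{j-b}^j\sqrt{\vtau_i}\,v_i\,d\theta\ge\frac\eps2\sqrt{\vtau_i(j)}.\]
Take $\ell_2$ norms over $i\in\mathcal{I}_{j,b}$. Minkowski's inequality and Lemmas~\ref{lem:jac} and~\ref{lem:track} give
\begin{equation}\label{eq:rank}
\Big(\sum_{i\in\mathcal{I}_{j,b}}\vtau_i(j)\Big)^{1/2}\le\frac6\eps\int_{j-b}^j\|\dot\vz\|_{\vtau}\,d\theta\le C\sum_{j-b\le k<j}t_k^{-1/2}.
\end{equation}
Let $k_j$ be the number of diagonal entries that change at step $j$. A refreshed entry changes only if its old or new value is nonzero, which has probability $O(\Lambda\vtau_i(j))$. For each $b$, the intervals in \eqref{eq:rank} are disjoint. Hence
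\[\sum_{j\ge1}\E\sqrt{k_j}\le\sum_{j\ge1}\sqrt{\E[k_j]}=O(\sqrt\Lambda\,S\log J).\]
If $k_j\le d$, we update both matrices by the Woodbury identity, working in $k_j\times k_j$ blocks. Otherwise, we recompute them in $d\times d$ blocks. Either way the time is $O(mn\sqrt{k_j})$. Step $0$ takes time $O(mn^{3/2})=O(mnS)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

\restatemain*
\begin{proof}
Define the \emph{ideal run} to be Algorithm~\ref{alg:cool} with exact observations and the exact estimates of Lemma~\ref{lem:lev}. Its estimates are fed to the data structure of Lemma~\ref{lem:maint}, and do not depend on that structure's coins. With probability $1-O(J\zeta)$, all steps are accurate and all approximations in Lemma~\ref{lem:maint} hold. We simulate the ideal run until one of these conditions fails.

\emph{One step.} Step $0$ uses Lemma~\ref{lem:init}, and inverts $\mh(\hat\vz^0)$ directly. Let $\calF_j$ consist of the estimates and coins through step $j$. It determines $\vw^{j+1}$ and $\tmh_j$. By Definition~\ref{def:obs}, $X_j$ still has law $\pi_j$ given $\calF_j$. So, up to error $\zeta$, Lemma~\ref{lem:warm} makes it a valid starting point for Proposition~\ref{prop:oracle} with target $\pi_{j+1}$. Writing $t:=t_{j+1}$, we choose
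\[\hat\vs_i:=e^{\hat\vz^j_i}\text{ for }i\le\barm,\qquad\hat\vs_i:=Y_{j+1}\text{ on the lid},\qquad\mm:=\frac{td}{4\barm}\tmh_j.\]
The condition on $\hat\vs$ follows from Fact~\ref{fact:slack} and Lemmas~\ref{lem:lid} and~\ref{lem:track}. The condition on $\mm$ holds since $\vw^{j+1}_i\ge\frac{td}{2\barm}$. For a standard Gaussian $\vg$, the vector $\tmh_j^{-1}\ma^\top\md_j^{1/2}\vg$ has covariance $\tmh_j^{-1}$, which provides the velocity sampler.

The lid row is minus the average of the cone rows, so its product with $\mm^{-1}$ is available. For the same reason, its $\mh(\hat\vz^j)^{-1}$-norm is at most the average of $\hat\vs_i$ over the cone rows, which is at most $C\,\E_{\pi_{j+1}}[y]\le CY_{j+1}$. Using $\sum_i\sqrt{\vsig_i}\le\sqrt{\barm d}$, we obtain
\[\kappa\le\barm+N+\sqrt{\frac{8\barm}{td}}\left(\sqrt{\barm d}+CN\right)=O\left(\frac{m\Lambda}{\sqrt t}\right).\]
Thus, given $\calF_j$, Proposition~\ref{prop:oracle} simulates the next observation with error $O(\zeta)$ and cost $mn\,t_{j+1}^{-1/2}\poly(\Lambda)$. Since $\|\hat\vz^{j+1}-\hat\vz^j\|_\infty=O(\eps)$ on accurate steps, $\tmh_j$ is a valid preconditioner for Lemma~\ref{lem:lev}.

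\emph{One run.} Sum over $j$, and add the cost in Lemma~\ref{lem:maint}. By \eqref{eq:S}, we simulate the ideal run with error $O(J\zeta)\le\delta/100$ and cost
\[B:=mnS\cdot\poly(\Lambda)\le mn^{3/2}\log\frac{2R}r\cdot\poly(\Lambda).\]
We reject any run that exceeds time $100B/\delta$ or attempts an undefined operation. By Markov's inequality, the error is then at most $\delta/50$. The expected time of a run is at most $2B$.

\emph{Repetition.} We repeat independent runs until one accepts. By Lemma~\ref{lem:final}, each accepts with probability at least $\frac1{12}$, so the expected total time is $O(B)$. The output has the law of one run conditioned on acceptance. This is within total variation $24\cdot\frac\delta{50}+O(\zeta)\le\delta$ of $\pi$.
\end{proof}

\section*{AI Disclosure}

The results and text of this paper were produced by an AI system, and have not been independently refereed.

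\end{document}
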